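# On the Frozen Phase of a Short-Range 4d Spin Glass in a magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that replica symmetry is broken in a nearest-neighbour Gaussian spin glass in a magnetic field, in four dimensions and in every other fixed dimension $d\ge3$. Each site carries a large but fixed number of Ising spins, and each link carries a random energy. At low temperature the overlap distribution has two separated peaks, uniformly in the volume, and we compute their positions and weights. We also show that the dynamical response stays below the static one at all times.

## 1 Introduction

Can a spin glass with short-range interactions freeze in a magnetic field? Mean Field theory predicts a phase with broken replica symmetry [2]. The droplet picture predicts that no such phase exists in any finite dimension [3].

Parisi, Ricci-Tersenghi and Ruiz-Lorenzo [1] studied the question numerically in the four-dimensional Edwards-Anderson (EA) model with a Gaussian field. From off-equilibrium simulations they estimated the minimum, mean and maximum of the overlap distribution $P(q)$, and found

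$$q_{\min}<\bar q<q_{\max}.\tag{1}$$

Later equilibrium simulations support a transition [4]. The interpretation of the dynamical data rests on a hypothesis of stochastic stability [5].

The strongest rigorous results are recent. Franz, Parisi and Ricci-Tersenghi [6] prove that the overlap fluctuates in one-dimensional and hierarchical models with long-range couplings. Aronow, Lopatto, Marinari and Parisi [7] prove that local overlaps in the EA model follow the Parisi law as $d\to\infty$. As they point out, this leaves open whether the state is unique at each fixed $d$. To our knowledge, (1) has not been proved for any finite-range spin glass with i.i.d. disorder in a fixed dimension.

In this paper we prove (1) for such a model, in every $d\ge3$ and for every field strength. The model is a lattice version of Derrida's random energy model [8], of the kind studied in [9,10]. It is not the EA model: it has $M$ spins per site, with $M$ large but independent of the volume, and its symmetry breaking is of the one-step type. For models of this kind, approximate renormalization puts the lower critical dimension above three [10], and it has been argued that one-step breaking survives in no finite dimension [11].

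The proof is a Peierls argument for the set where two replicas agree. We use two existing tools. One is the log-concavity of the disorder conditioned on a replica, together with shifts of that disorder; see [6,7] and the references in [7]. The other is the coarse graining of contours developed for the random field Ising model [13,14]. The main new step is an entropy inequality that cancels the volume terms exactly and leaves a surface term.

The next section defines the model and derives this inequality. Section 3 states and proves the theorem. Section 4 contains the conclusions.

## 2 The model and the observables

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$, with $d\ge3$, $L=2^j\ge16$ and $N=L^d$. Each site carries $\sigma_x\in\{\pm1\}^M$. The Hamiltonian is

$$\mathcal H(\sigma)=-\sqrt M\sum_{e=(x,y)}J_e(\sigma_x,\sigma_y)-\sum_x h_x\cdot\sigma_x ,\tag{2}$$

where $e$ runs over nearest-neighbour links. All entries of all the matrices $J_e$ are independent standard Gaussians. Equivalently, every product of the $2M$ spins of a link has its own Gaussian coupling. The components of the fields $h_x$ are independent centred Gaussians of variance $h_0^2\ge0$.

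Let $G$ be the standard Gaussian vector of all the disorder, and let $\mu$ be the Gibbs measure at $\beta=1/T$. The symbols $\mathbb E$ and $\mathbb P$ refer to both disorder and spins. Replicas $\sigma,\sigma'$ are independent given $G$ unless we say otherwise. Their overlap

$$q=\frac1{MN}\sum_x\sigma_x\cdot\sigma'_x$$

has law $P(q)$ and mean $\bar q$. The replicas *agree* at $x$ if $\sigma_x=\sigma_x'$.

For $h\sim\mathcal N(0,h_0^2)$ put

$$\psi(\beta)=\mathbb E\log2\cosh(\beta h)+d\beta^2/2 .$$

The function $\psi-\beta\psi'$ decreases strictly from $\log2$ to $-\infty$. Call its zero $\beta_c=1/T_c$, and set

$$q_0=\mathbb E\tanh^2(\beta_ch),\qquad e_c=\psi'(\beta_c)=\psi(\beta_c)/\beta_c .$$

From now on $T<T_c$. Constants $C,c>0$ depend only on $d,h_0,T$, and $M$ is large in terms of these. **All estimates are uniform in $L$.**

We write $\mu(\sigma_A)$ and $\mu(\sigma_A|\sigma_F)$ for marginal and conditional probabilities evaluated at the sample. Shannon entropy and mutual information are $H$ and $I$, and $s_0=H(\sigma|G)/N$. For $B\subset\Lambda$:

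- $\partial B$ is the set of links with exactly one end in $B$.
- $U_B$ is the part of $-\beta\mathcal H$ that involves only spins in $B$.
- $Z_B$ and $\mu_B$ are the partition function and Gibbs measure of $U_B$.

For $\sigma\sim\mu$ we define

$$\Psi(B)=-\log\mu_B(\sigma_B)=\log Z_B-U_B(\sigma).$$

Let $p$ be the probability that two replicas agree at both ends of a given link, and put $\lambda=\beta\sqrt M$. Gaussian integration by parts gives

$$\mathbb E J_e(\sigma_x,\sigma_y)=\lambda(1-p)=b\sqrt M,\qquad b:=\beta(1-p).\tag{3}$$

Let $X$ be the disorder after the gauge transformation that sends $\sigma$ to the all-plus configuration $\mathbf 1$. Thus $J_e(a,a')$ is replaced by $J_e(\sigma_xa,\sigma_ya')$ and $h_x$ by $\sigma_xh_x$, with componentwise products. We call $Y$ *$v$-subgaussian* if $\mathbb Ee^{t(Y-\mathbb EY)}\le e^{t^2v/2}$ for all real $t$. The quantity $\sqrt v$ is subadditive, also for dependent variables.

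**Lemma 1** (cf. [7]). *The configuration $\sigma$ is uniform and independent of $X$. Every $K$-Lipschitz function of $X$ is $K^2$-subgaussian.*

*Proof.* The law of $G$ is gauge invariant. Hence, given $\sigma$, the density of $X$ is proportional to

$$\exp\big(-|X|^2/2+U_\Lambda(\mathbf1;X)-\log Z_\Lambda(X)\big).\tag{4}$$

Here $U_\Lambda$ is linear in $X$ and $\log Z_\Lambda$ is convex, so the exponent has Hessian at most $-\mathrm{Id}$. Under this condition the Bakry-Émery criterion and Herbst's argument give the stated bound [15]. ∎

**Lemma 2.** *For all $A,B\subset\Lambda$, the difference $\Psi(B)-\Psi(A)$ is $CM|A\triangle B|$-subgaussian.*

*Proof.* Passing through $A\cap B$, we may assume $A\subset B$. The variable $(U_B-U_A)(\sigma)$ is linear in $X$, with squared norm at most $CM|B\setminus A|$, so Lemma 1 applies to it. Next,

$$\log Z_B-\log Z_A=M|B\setminus A|\log 2+\int_0^1\langle U_B-U_A\rangle_\theta\,d\theta ,$$

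where $\langle\cdot\rangle_\theta$ is the Gibbs average for $U_A+\theta(U_B-U_A)$. Lemma 1 holds for each of these systems. Apply Jensen's inequality to the thermal average and then to the integral. ∎

**Lemma 3.** *For every $B\subset\Lambda$,* $\ \mathbb E\Psi(B)\ge s_0|B|+b^2M|\partial B|/4$.

*Proof.* For a set $S$ of coordinates, let $\mathcal K(S)$ be the relative entropy of $X_S$ with respect to the standard Gaussian. We use Shearer's inequality for a product reference measure [16]: if each coordinate of $S$ lies in at most $k$ of the sets $S_i\subset S$, then $\sum_i\mathcal K(S_i)\le k\,\mathcal K(S)$.

Let $[B]$ denote the coordinates that enter $U_B$. By Lemma 1,

$$\mathcal K([B])=I(\sigma_B;G_{[B]})=M|B|\log2-H(\sigma_B|G_{[B]}).$$

In particular $\mathcal K([\Lambda])=N(M\log2-s_0)$.

Enlarge $[B]$ to $[B]^+$ by adding the $|\partial B|/2$ links that leave $B$ in a positive coordinate direction. The translates of $[B]^+$ cover each coordinate exactly $|B|$ times. Therefore

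$$\mathcal K([B]^+)\le|B|(M\log2-s_0).$$

By (3), each added link has a coordinate of mean $b\sqrt M$, whose relative entropy is at least $b^2M/2$. So $\mathcal K([B]^+)\ge\mathcal K([B])+b^2M|\partial B|/4$. Finally $\mathbb E\Psi(B)\ge H(\sigma_B|G_{[B]})$, because $\mu_B$ depends only on $G_{[B]}$. ∎

## 3 Analytical results

Let $C(t)$ be the spin autocorrelation function of the stationary single-spin heat-bath dynamics, averaged over the disorder. Put $\varepsilon_M=\exp(-M^{1/17})$.

**Theorem.** *Fix $d\ge3$, $h_0\ge0$, $0<T<T_c$ and $\varepsilon>0$. There is $M_0$ such that the following statements hold for every $M\ge M_0$.*

**(a)** *For all $L=2^j\ge16$,*

$$\mathbb P(|q-q_0|\le\varepsilon)\ge\frac T{T_c}-\varepsilon,\qquad \mathbb P(q\ge1-\varepsilon)\ge1-\frac T{T_c}-\varepsilon .$$

*In particular, for small $\varepsilon$, every limit point of $P(q)$ as $L\to\infty$ satisfies (1).*

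**(b)** *Let $\sigma,\sigma'$ each have law $\mu$ given $G$, and let them be coupled in any way. For all these $L$ and all sites $x,y$,*

$$\mathbb P(\sigma_x=\sigma'_x,\ \sigma_y\ne\sigma'_y)\le\varepsilon_M .$$

**(c)** *For every $t\ge0$,* $\ \liminf_{L\to\infty}C(t)\ge1-2\varepsilon_M$.

The core is (b). We show that a wall between agreement and disagreement is unlikely unless the spins on the agreeing side can be predicted from the disorder on that side. Lemma 3 excludes this on average, with a margin proportional to the area. We then show that fluctuations are unlikely to use up the margin for any contour around a given site.

### 3.1 The energy and the Gibbs weights

**Lemma 4.** *As $M\to\infty$, we have $b\to\beta_c$ and $e:=-\mathbb E\mathcal H/(MN)\to e_c$. Hence $p\to1-T/T_c>0$.*

*Proof.* Bound $\mathcal K([\Lambda])$ below by a sum over single coordinates. Each link contributes at least $b^2M/2$. A field coordinate $X_i$ contributes at least $t\,\mathbb EX_i-\mathbb E\log\cosh(tX_i)$, since $e^{tx}/\cosh(tx)$ has Gaussian mean one. Moreover $|X_i|$ is distributed as the modulus of a standard Gaussian. The fields contribute $e-db$ to $e$. Taking $t=\beta_ch_0$ gives

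$$0\le s_0/M\le\beta_c(e_c-e)-d(b-\beta_c)^2/2 .\tag{5}$$

We claim that $\mathbb E\max(-\mathcal H)\ge MN(e_c-o(1))$. Fix $\beta'<\beta_c$ and a small $\eta>0$. Put $v=\mathbb E\,h\tanh(\beta'h)$ and

$$\Omega_x=\{a\in\{\pm1\}^M:h_x\cdot a\ge M(v-\eta)\}.$$

The product measure proportional to $e^{\beta'h_x\cdot a}$ has typical entropy per spin $\psi(\beta')-\beta'\psi'(\beta')+d\beta'^2/2$, which exceeds $d\beta'^2/2$. By the law of large numbers, with probability $1-o(1)$,

$$|\Omega_x|\,p_*^d\ge1,\qquad p_*=\mathbb P\big(\mathcal N(0,1)\ge\beta'\sqrt M\big).$$

Call such sites regular, and condition on the fields.

Let $\mathcal N_*$ count the configurations of the regular sites, with $\sigma_x\in\Omega_x$, for which every link between regular sites has $J_e\ge\beta'\sqrt M$. A set $A$ contains at most $d|A|$ links. Summing over the agreement set $A$ of two configurations,

$$\frac{\mathbb E\mathcal N_*^2}{(\mathbb E\mathcal N_*)^2}\le\sum_A\prod_{x\in A}\frac1{|\Omega_x|p_*^d}\le2^N .$$

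So $\mathbb P(\mathcal N_*>0)\ge2^{-N}$. The maximum of $\sum J_e$ over these links, with $\sigma_x\in\Omega_x$, is $\sqrt{dN}$-Lipschitz. By Gaussian concentration its mean is at least $\beta'\sqrt M$ per link, minus $CN$ in total.

At the other sites align the spins with the fields. The remaining links then have mean zero. We obtain the lower bound $MN(\psi'(\beta')-\eta-o(1))$, which proves the claim.

Since $\mathbb E\log Z_\Lambda=Ns_0+\beta MNe$, the claim gives $s_0/M\ge\beta(e_c-e)-o(1)$. Compare with (5) and use $\beta>\beta_c$. ∎

The next lemma is where we use $p\ge c$.

**Lemma 5.** *For $W\subset\Lambda$ and $w\ge|W|$,*

$$\mathbb P\big(\mu(\sigma_W)<e^{-M^{3/4}w}\big)\le e^{-M^{1/5}w}.$$

*Also $H(\sigma_x|G)\le2M^{3/4}$.*

*Proof.* Given a set $\mathcal E$ of links, let $Y$ count those at whose two ends $\sigma$ and $\sigma'$ agree. Let $\langle\cdot\rangle'$ average over $\sigma'$ only. Let $D$ be the vector equal to $t/\lambda$ on the all-plus entries of these links and zero elsewhere. Translating $X$ by $D$ in (4) gives

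$$\mathbb Ee^{D\cdot X}=e^{|D|^2/2+t|\mathcal E|}\;\mathbb E\big[1/\langle e^{tY}\rangle'\big].$$

By Lemma 1 and (3), the left side is at most $e^{|D|^2/2+t(1-p)|\mathcal E|}$. Hence

$$\mathbb E\big[1/\langle e^{tY}\rangle'\big]\le e^{-tp|\mathcal E|}.\tag{6}$$

Take $t=\sqrt M$, and assume $W\neq\emptyset$. For $W'\subset W$, let $\mathcal E$ consist of the links leaving $W'$-sites in the first positive direction. Outside an event of probability $e^{-cM^{1/4}w}$, (6) gives

$$\langle e^{tY}\rangle'\ge2e^{tp|W'|/2}\qquad\text{for all }W'\subset W\text{ with }|W'|\ge M^{-1/4}w .$$

Then $Y>p|W'|/2$ has $\sigma'$-probability at least $e^{-tw}$. So some $W''\subset W'$ with $|W''|\ge p|W'|/2$ has $\mu(\sigma_{W''})\ge e^{-(t+1)w}$.

Remove $W''$ and repeat, starting from $W'=W$. After $k=O(\log M)$ rounds we have a partition $W_0,\dots,W_k$ of $W$, with empty parts allowed, such that $|W_0|\le M^{-1/4}w$ and

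$$\Pi:=2^{-M|W_0|}\prod_{i\ge1}\mu(\sigma_{W_i})\ge\exp\big(-(M^{3/4}\log2+k(t+1))\,w\big).$$

For each fixed partition, $\Pi$ is a probability distribution on $\sigma_W$, so $\mathbb E[\Pi/\mu(\sigma_W)]=1$. Thus $\mu(\sigma_W)\ge e^{-tw}\Pi$ for all partitions, except with probability $(k+1)^we^{-tw}$. This proves the first statement. The second follows by Cauchy-Schwarz, since $\mathbb E\log^2\mu(\sigma_x)\le CM^2$. ∎

### 3.2 The cost of a wall

Fix $B$ with $n=|\partial B|\ge1$. Let $\mathsf I\subset B$ and $\mathsf O\subset B^c$ be the sets of endpoints of $\partial B$. We call $\partial B$ a *wall* for two configurations if they agree on $\mathsf I$ and disagree at every site of $\mathsf O$.

We reveal the couplings on $\partial B$ gradually, as in Föllmer's representation of a density by a drift [19]. Using independent Brownian bridges, write each of them as the endpoint of a Brownian motion $J(t)$, $0\le t\le1$. Let $\mathcal F_t$ be generated by these motions up to time $t$ and by all the other disorder.

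For a configuration $\omega$ on $\mathsf I\cup\mathsf O$, let $\phi^\omega$ be the indicator vector of the $n$ entries of $J$ that $\omega$ uses. Put $\nu_t(\omega)=\mathbb E[\mu(\omega)|\mathcal F_t]$. The gradient of $\mu(\omega)$ in $J$ is $\lambda\mu(\omega)(\phi^\omega-\langle\phi^{\sigma'}\rangle')$, so Itô's formula gives

$$d\nu_t(\omega)=\nu_t(\omega)\,v_t^\omega\cdot dJ(t),\qquad v_t^\omega=\lambda(\phi^\omega-r_t^\omega),\tag{7}$$

where

$$r_t^\omega=\mathbb E\big[\phi^{\sigma'}\,\big|\,\mathcal F_t,\ \sigma_{\mathsf I\cup\mathsf O}=\omega\big].$$

Let $\hat r_t^\omega$ be $r_t^\omega$ with the entries used by $\omega$ set to zero, and put $\Xi(\omega)=\int_0^1|\hat r_t^\omega|^2dt$.

**Lemma 6.** $\ \mathbb P\big(\Xi(\sigma_{\mathsf I\cup\mathsf O})>M^{-1/10}n\big)\le e^{-M^{1/5}n}$.

*Proof.* Fix $t$ and put $y=(1-t)b\sqrt M$. Let $Y_e$ be the increment over $[t,1]$ of the entry that $\sigma'$ uses on $e$. It is $(1-t)J_e(\sigma'_x,\sigma'_y)$ plus an independent Gaussian of variance $t(1-t)$. By Lemma 1, each of the $2^n$ sums $\sum_e\pm(Y_e-y)$ is centred and $n$-subgaussian. Hence

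$$\mathbb E\exp\sum_e|Y_e-y|\le C^n .$$

Now condition on $\mathcal F_t$ and on $\omega=\sigma_{\mathsf I\cup\mathsf O}$. By (7) and Girsanov's theorem, $J$ is a Brownian motion with drift $v^\omega$. This drift is nonpositive on the entries that $\omega$ does not use. On those entries the increment of $J$ over $[t,1]$ is therefore at most a conditionally centred Gaussian $V_i$ of variance $1-t$. It follows that

$$y\,\hat r_t^\omega\cdot\phi^{\sigma'}\le\sum_e|Y_e-y|+\sum_i\hat r^\omega_{t,i}|V_i| .$$

The left side has conditional mean $y|\hat r_t^\omega|^2$. The last sum has conditional mean at most $n$. Jensen's inequality, applied to the conditional mean and then to $t$, gives

$$\mathbb E\exp\int_0^1(1-t)\,b\sqrt M\,|\hat r_t^\omega|^2dt\le C^n .$$

So the integral is at most $M^{1/4}n$, except with probability $C^ne^{-M^{1/4}n}$. Split it at $1-t=M^{-1/8}$ and use $|\hat r_t^\omega|^2\le n$. This gives $\Xi\le CM^{-1/8}n$. ∎

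Call a configuration $\sigma$ *good for $B$* if

$$\mu(\sigma_{\mathsf I\cup\mathsf O})\ge e^{-2M^{3/4}n},\qquad \Xi(\sigma_{\mathsf I\cup\mathsf O})\le M^{-1/10}n,\qquad \mu_B(\sigma_{\mathsf I})\le e^{-\beta_c^2Mn/5}.\tag{8}$$

**Lemma 7.** *With probability at least $1-e^{-cMn}$, the set $\partial B$ is not a wall for any two configurations that are both good for $B$.*

*Proof.* Let $\omega=(\xi,\zeta)$ and $\omega'=(\xi,\zeta')$, where $\xi$ lives on $\mathsf I$ and $\zeta,\zeta'$ differ at every site of $\mathsf O$. They use disjoint entries of $J$. All entries of $r^\omega$ and $r^{\omega'}$ lie in $[0,1]$, so

$$v^\omega\cdot v^{\omega'}=\lambda^2\big(r^\omega\cdot r^{\omega'}-\phi^\omega\cdot r^{\omega'}-\phi^{\omega'}\cdot r^\omega\big)\le\lambda^2\,\hat r^\omega\cdot\hat r^{\omega'} .$$

By (7), the variable

$$\mathcal M=\mu(\omega)\mu(\omega')\exp\Big(-\int_0^1v_t^\omega\cdot v_t^{\omega'}dt\Big)$$

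satisfies $\mathbb E[\mathcal M|\mathcal F_0]\le\nu_0(\omega)\nu_0(\omega')$. If both configurations are good, then $\mathcal M\ge e^{-CM^{9/10}n}$. Summing over $\omega,\omega'$, the conditional probability that a good pair exists is at most

$$e^{CM^{9/10}n}\sum_\xi\nu_0(\xi)^2\le e^{CM^{9/10}n}\max_\xi\nu_0(\xi).\tag{9}$$

Here $\nu_0(\xi)$ is the marginal on $\mathsf I$, and $\xi$ is restricted by the third condition in (8).

Put $f(\xi)=\log\sum_\zeta\mu_{B^c}(\zeta)\exp(\lambda\phi^{(\xi,\zeta)}\cdot J)$. By Jensen's inequality,

$$\mu(\xi)=\frac{\mu_B(\xi)e^{f(\xi)}}{\sum_{\xi'}\mu_B(\xi')e^{f(\xi')}}\le\mu_B(\xi)\exp\Big(f(\xi)-\sum_{\xi'}\mu_B(\xi')f(\xi')\Big).$$

Given $\mathcal F_0$, the law of $f(\xi)$ does not depend on $\xi$. The last exponent is thus centred, and it is $2\lambda\sqrt n$-Lipschitz in $J$. For $0\le t\le1$ we get

$$\nu_0(\xi)\le\mathbb E[\mu(\xi)^t|\mathcal F_0]\le\mu_B(\xi)^t\,e^{2t^2\lambda^2n}.$$

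The choice $t=\beta_c^2/(20\beta^2)$ gives $\nu_0(\xi)\le\exp(-\beta_c^4Mn/(200\beta^2))$. Insert this in (9). ∎

### 3.3 Contours

Let $\mathcal B_n(x)$ be the family of sets $B$ with $|\partial B|=n$ for which some walk from $x$, of length at most $C_1n$, touches every link of $\partial B$. Here $C_1=C_1(d)$ is a large constant. Counting walks gives $|\mathcal B_n(x)|\le e^{Cn}$.

**Lemma 8.** *If $B$ and $B^c$ are nonempty and connected, then $B\in\mathcal B_{|\partial B|}(x)$ for every $x$ in the smaller of the two sets.*

*Proof.* We use the parity argument of [17]. Call two links adjacent if they share a plaquette. If every component of $\partial B$ has at least $L/10$ links, join each component to $x$ by a path of length at most $dL$.

Otherwise some component $\Gamma$ lies in a cube of side at most $|\Gamma|+1<L/2$. It meets each plaquette in an even number of links. The plaquettes, together with $d$ straight loops that avoid the cube, generate all cycles. Hence $\Gamma=\partial A$ for some set $A$. Since $B$ and $B^c$ are connected, $\Gamma=\partial B$. The smaller set then lies in the cube. ∎

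We now coarse-grain, in the spirit of [13]. The variant below removes very little volume, and this one-sided property is essential in Section 3.4.

**Lemma 9.** *Let $B\in\mathcal B_n(x)$, with $B$ or $B^c$ contained in a cube of side $\ell$. There are sets $B=B_0,B_1,\dots,B_j$, with $B_j\in\{\emptyset,\Lambda\}$, such that $A_k=B_{k+1}\setminus B_k$ and $D_k=B_k\setminus B_{k+1}$ have the following properties.*

1. *They are disjoint unions of cubes of side $2^k$, of total volume at most $Cn2^{9k/8}$. In particular both are empty unless $2^k\le Cn^{8/15}$.*
2. $\sum_k|A_k|\le C\ell n$ *and* $\sum_k2^{-k}|D_k|\le Cn$.
3. *If $B_k\ne B_{k+1}$, this pair and its cubes belong to a family that depends only on $x,n,k$ and has at most $\exp(Cn2^{-7k/4})$ members.*

*Proof.* Extend $B$ periodically. Let $\rho_k(y)$ be its density in $y+[0,2^k)^d$. With $\mathbf e_i$ the unit vectors, put

$$\nabla_k^i(y)=2^{-k}\big(\rho_k(y+2^k\mathbf e_i)-\rho_k(y)\big),\qquad V_k=\sum_i\sum_{y\in\Lambda}|\nabla_k^i(y)| .$$

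Then $\nabla^i_{k+r}(y)$ is the average of $\nabla_k^i(y+2^k(u+t\mathbf e_i))$ over integer points $u\in[0,2^r)^d$ and $t\in[0,2^r)$. Hence $V_k\le V_0=n$.

Let $m_k^i(y)$ be the smaller of two numbers: the sum of the positive parts, and the sum of the negative parts, of $\nabla_k^i(y+2^ku)$ over $u\in[0,8)^d$. The cancellation in the average with $r=3$ gives $\sum_{i,y}m_k^i(y)\le C(V_k-V_{k+3})$. Therefore

$$\sum_{k}\sum_{i,y}m_k^i(y)\le Cn .\tag{10}$$

Shift the dyadic partitions of $\Lambda$ by a uniform random vector, and take $\theta$ uniform in $[1/4,3/4]$. For a cube $Q$ of side $2^k$, let $g(Q)$ be the largest density of $B$ in the $3^d$ cubes formed by $Q$ and its neighbours. For $k\ge1$, let $B_k$ be the union of the cubes with $g(Q)>\theta$.

Let $Q'$ be the parent of $Q$. The cube $Q'$ and its neighbours form a $6^d$ array of cubes of side $2^k$, with lowest corner $y$, say. The neighbours of $Q$ have coordinates in $\{1,\dots,4\}^d$ in this array.

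In each coordinate $i$, choose the direction along which $\rho_k$ can decrease by a total of at most $2^km_k^i(y)$. These directions select a corner neighbour of $Q'$, whose coordinates are $\{4,5\}$ or $\{0,1\}$ on each axis. Each of its subcubes is reached from each neighbour of $Q$ by moving only in the chosen directions. Consequently

$$g(Q)-g(Q')\le2^k\sum_im_k^i(y).$$

We also have $|g(Q)-g(Q')|\le2^k\sum_i\sum_{u\in[0,8)^d}|\nabla_k^i(y+2^ku)|$.

Average over $\theta$ and the shift, and use (10). The mean of $\sum_k2^{-k}|D_k|$ is at most $Cn$, and the mean of $|A_k|+|D_k|$ is at most $C2^kn$. For $k=0$ these bounds are immediate, since $B\triangle B_1$ lies within distance $C$ of $\partial B$. Also, $B_k$ is constant once $2^k\ge2\ell$. Apply Markov's inequality to the two sums in item 2 and to $\sum_k2^{-9k/8}(|A_k|+|D_k|)$. Some choice of shift and $\theta$ satisfies items 1 and 2.

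Since $d\ge3$, the set $A_k\cup D_k$ has at most $n_k=Cn2^{-15k/8}$ cubes. Each lies within distance $C2^k$ of $\partial B$. List them in their order along the walk from $x$. The successive displacements of their corners have total length at most $Cn$. The number of such lists is at most $(Cn/n_k)^{Cn_k}\le\exp(Cn2^{-7k/4})$. The lists for the levels $k,k+1,\dots$, together with $B_j$, determine $B_k$ and $B_{k+1}$. This proves item 3. ∎

### 3.4 The thermal entropy

Lemma 3 concerns all the spins of $B$, whereas (8) concerns only those in $\mathsf I$. The difference is a thermal entropy. With $S(A)=-\log\mu(\sigma_A|\sigma_{A^c})$, the Markov property gives

$$-\log\mu_B(\sigma_{\mathsf I})=\Psi(B)-S(B\setminus\mathsf I).\tag{11}$$

We compare $S$ with an additive function. Order the sites uniformly at random, and let $P_x$ be the set of predecessors of $x$. Define

$$s_x=\text{average over the order of }-\log\mu(\sigma_x|\sigma_{P_x}),\qquad s(A)=\sum_{x\in A}s_x .$$

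Then $s_x\ge0$, $\ s(\Lambda)=\Psi(\Lambda)$ and $\mathbb Es_x=s_0$.

For a power of two $R\in[8,L]$, let $F=\{y:\ y_i\equiv z_i \bmod R\text{ for some }i\}$ be a grid with a uniform random shift $z$. Call $x$ *deep* if its distance from $F$ is at least $R/4$. This has probability at least $2^{-d}$. Let $s_x^R$ be the average of $-\log\mu(\sigma_x|\sigma_{P_x\cup F})$ over the order and over the grids for which $x$ is deep. Put $s^R(A)=\sum_{x\in A}s^R_x$ and $\delta(R)=s_0-\mathbb Es_x^R$.

**Lemma 10.** *For every $A\subset\Lambda$:*

1. *Each of $S(A)-s(A)$, $\ s(A)+\log\mu(\sigma_A)$ and $2^{-d}(s^R(A)-s(A))$ satisfies $\mathbb Ee^{(\cdot)}\le1$.*
2. *$S(A)$ is $CM|A|$-subgaussian, with mean at most $s_0|A|$. The variable $s^R(A)$ is $CMR^{2d}|A|$-subgaussian.*
3. $0\le\delta(R)\le C_0M^{3/4}/R$, *with $C_0=C_0(d)$.*

*Proof.* Fix the order and disjoint sets $A',F'$. For any probability kernels $\kappa_x$, successive conditioning gives

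$$\mathbb E\prod_{x\in A'}\frac{\kappa_x(\sigma_x|\sigma_{P_x\cup F'})}{\mu(\sigma_x|\sigma_{P_x\cup F'})}=1 .$$

We use three choices:

- $A'=A$, $F'=A^c$ and $\kappa_x=\mu(\cdot|\sigma_{P_x})$;
- $A'=A$, $F'=\emptyset$ and $\kappa_x=\mu(\cdot|\sigma_{P_x\cap A})$;
- $A'$ the deep sites of $A$, $F'=F$ and $\kappa_x=\mu(\cdot|\sigma_{P_x})$.

Averaging over orders and grids with Jensen's inequality proves item 1. It also gives $\mathbb ES(A)\le s_0|A|$.

The function $S(A)$ depends only on the part of $X$ at the sites of $A$ and on the links touching $A$. Its gradient has norm at most $C\sqrt M$ on each such site or link. The function $s_x^R$ is an average of differences $S(A')-S(A'\setminus\{x\})$, with $A'$ inside the grid cell of $x$. It obeys the same gradient bound and has range $CR$. Lemma 1 now gives item 2.

Finally, $\delta(R)$ is the average of $I(\sigma_x;\sigma_F|\sigma_{P_x},G)$, conditioned on $x$ being deep. For a fixed order and grid these informations sum over $x$ to $H(\sigma_F|G)$. By Lemma 5 this is at most $2M^{3/4}dN/R$. Translation invariance gives item 3. ∎

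Item 3 loses an amount $M^{3/4}n$ on every scale, which is too much. The absence of walls on smaller scales improves it, so we argue by induction.

**Proposition 11.** *For all $x$ and $n$, a Gibbs sample is good for every $B\in\mathcal B_n(x)$ with probability at least $1-\exp(-(Mn)^{1/16})$.*

*Proof.* For $\ell$ a power of two, consider two statements.

- $\mathcal G(\ell)$: the proposition holds for the sets $B$ such that $B$ or $B^c$ lies in a cube of side $\ell$.
- $\mathcal D(\ell)$: for all admissible $R$, $\ \delta(R)\le C_0M^{3/4}/\ell+R^{-8d}$.

Lemma 10 gives $\mathcal D(8)$. We prove that $\mathcal D(\ell)$ implies $\mathcal G(2\ell)$, and that $\mathcal G(\ell)$ implies $\mathcal D(\ell)$ for $\ell\le L/2$. The threshold on $M$ will not depend on $\ell$. The proposition is $\mathcal G(L)$.

*Step 1: $\mathcal D(\ell)$ implies $\mathcal G(2\ell)$.* By Lemmas 5 and 6, the first two conditions in (8) hold for all $B\in\mathcal B_n(x)$, except with probability $e^{Cn-M^{1/5}n}$.

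For the third condition put $\Phi=\Psi-s$, so that $\Phi(\emptyset)=\Phi(\Lambda)=0$. A tilde will denote subtraction of the mean, taken for a fixed set. With the sets of Lemma 9,

$$\tilde\Phi(B)=\sum_k\Big[\tilde\Psi(B_k)-\tilde\Psi(B_{k+1})+\tilde s(A_k)-\tilde s(D_k)\Big].\tag{12}$$

Put

$$u_k=M^{1/6}n2^{-7k/4},\qquad R_k=2^{3+\lfloor k/(4d)\rfloor}\le L .$$

Then $R_k^d\le C2^{k/4}$ and $R_k^{-8d}\le2^{-2k}$. Fix a member of the family in Lemma 9(3), with the volume bound of Lemma 9(1). The next three estimates hold except with probability $Ce^{-u_k}$.

First, by Lemma 2,

$$|\tilde\Psi(B_k)-\tilde\Psi(B_{k+1})|\le C\sqrt{Mn2^{9k/8}u_k}=CM^{7/12}n2^{-5k/16}.$$

Second, by Lemma 10, $s(A_k)\ge s^{R_k}(A_k)-2^du_k$, and hence

$$\tilde s(A_k)\ge-\delta(R_k)|A_k|-CM^{7/12}n2^{-k/16}-2^du_k .$$

Third, let $W$ be the union of the boundary layers of the cubes of $D_k$, so that $|W|\le2d\,2^{-k}|D_k|$. By Lemma 10(1) and the Markov property,

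$$s(D_k)\le u_k-\log\mu(\sigma_{D_k})=u_k-\log\mu(\sigma_W)+S(D_k\setminus W).$$

Use Lemma 5 with $w=|W|+n2^{-7k/4}$, and Lemma 10(2). This gives

$$\tilde s(D_k)\le u_k+CM^{3/4}\big(2^{-k}|D_k|+n2^{-7k/4}\big)+CM^{7/12}n2^{-5k/16}.$$

Only levels with $2^k\le Cn^{8/15}$ contribute, and for these $u_k\ge cM^{1/6}n^{1/15}$. By Lemma 9(3), the three estimates hold for all $B$ and $k$ at once, except with probability $C\exp(-cM^{1/6}n^{1/15})$.

By $\mathcal D(\ell)$ and Lemma 9,

$$\sum_k\delta(R_k)|A_k|\le\frac{C_0M^{3/4}}{\ell}\,C\ell n+Cn\sum_k2^{-2k+9k/8}\le CM^{3/4}n .$$

Summing in (12), and using Lemma 9(2) for the sets $D_k$, we get $\tilde\Phi(B)\ge-CM^{3/4}n$. Lemma 3 then gives

$$\Phi(B)\ge b^2Mn/4-CM^{3/4}n .$$

Lastly, Lemma 10(1) gives $S(B\setminus\mathsf I)\le s(B)+u_0$ for all $B\in\mathcal B_n(x)$, except with probability $e^{Cn-u_0}$. By (11) and $b\to\beta_c$, the third condition in (8) holds. The total failure probability is below $\exp(-(Mn)^{1/16})$ for large $M$.

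*Step 2: $\mathcal G(\ell)$ implies $\mathcal D(\ell)$.* For $R>\ell$ use Lemma 10(3). For $R\le\ell$, take independent grids $F$ and $F'$, of meshes $R$ and $\ell$, with $x$ deep in both. Let $\mathcal C=(G,\sigma_{P_x\cup F'})$. By the chain rule,

$$\delta(R)\le\delta(\ell)+\max I(\sigma_x;\sigma_F|\mathcal C),\tag{13}$$

where the maximum is over orders and such grids.

Let $\sigma'$ be a conditionally independent copy of $\sigma$ given $\mathcal C$. It is again a Gibbs sample. The disagreement cluster $K$ of $x$ lies in a cell of $F'$.

Suppose that $K$ meets $F$. Let $B$ be the component of $K^c$ that contains the complement of the cell. Then $B^c$ is connected and lies in the cell, and $\partial B$ is a wall with at least $R/4$ links. By Lemmas 7 and 8 and $\mathcal G(\ell)$,

$$\eta:=\mathbb P(K\cap F\ne\emptyset)\le\sum_{n\ge R/4}\Big(2e^{-(Mn)^{1/16}}+e^{Cn-cMn}\Big)\le e^{-c(MR)^{1/16}} .$$

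As in [18], exchanging $\sigma$ and $\sigma'$ on $K$ preserves their joint conditional law. Make this exchange when $K$ misses $F$, and let $\hat\sigma_x$ be the resulting value of the first replica at $x$. Then $(\hat\sigma_x,\sigma_F,\mathcal C)$ has the law of $(\sigma_x,\sigma_F,\mathcal C)$, and $\mathbb P(\hat\sigma_x\ne\sigma_x')\le\eta$. Fano's inequality gives

$$I(\sigma_x;\sigma_F|\mathcal C)=H(\sigma'_x|\sigma_F,\mathcal C)-H(\hat\sigma_x|\sigma_F,\mathcal C)\le H(\sigma_x'|\hat\sigma_x)\le M\eta+2\sqrt\eta\le R^{-8d}.$$

Insert this in (13), and bound $\delta(\ell)$ by Lemma 10(3). ∎

### 3.5 $q_{\min}$, $\bar q$ and $q_{\max}$

*Proof of (b).* Suppose the two configurations agree at $x$ and disagree at $y$. Remove the agreement cluster of $x$, and let $B^c$ be the component of $y$ in what remains. Then $B$ and $B^c$ are connected, and $\partial B$ is a wall. By Lemma 8, $B\in\mathcal B_n(x)\cup\mathcal B_n(y)$ for some $n$.

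Proposition 11 applies to each configuration separately, and Lemma 7 covers all pairs of configurations. The probability is therefore at most

$$2\sum_{n\ge1}\Big(2e^{-(Mn)^{1/16}}+e^{Cn-cMn}\Big)\le\varepsilon_M .\qquad∎$$

*Proof of (a).* Let $\kappa$ be the fraction of sites at which two independent replicas agree. By (b),

$$\mathbb E\,\kappa(1-\kappa)\le\varepsilon_M,\qquad|\mathbb E\kappa-p|\le\varepsilon_M .$$

By Lemma 4, as $M\to\infty$, $\kappa$ converges in law to a Bernoulli variable of mean $1-T/T_c$, uniformly in $L$. Since $q\ge2\kappa-1$, the second inequality in (a) follows.

It remains to show that $q$ is near $q_0$ when $\kappa$ is small. Fix $\eta>0$. By Lemmas 1 and 4, both replicas satisfy $-\mathcal H\ge MN(e_c-\eta)$ with probability $1-o(1)$. Given the fields, the expected number of pairs with these energies, with $\kappa\le\eta$ and with $|q-q_0|>\varepsilon$, is at most

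$$e^{-2\beta_cMN(e_c-\eta)}\;e^{d\beta_c^2MN(1+\eta)}\prod_{x,i}\big(2\cosh\beta_ch_{x,i}\big)^2\;\mathbb Q(|q-q_0|>\varepsilon).$$

This is the exponential Markov inequality with parameter $\beta_c$. Under $\mathbb Q$, all spins of both replicas are independent, with means $\tanh\beta_ch_{x,i}$.

Apply the law of large numbers to the fields and Hoeffding's inequality to $\mathbb Q$. Since $\beta_ce_c=\psi(\beta_c)$, the bound is at most $2\exp(MN(C\eta-\varepsilon^2/8))$ with probability $1-o(1)$. For small $\eta$ it tends to zero. This proves the first inequality.

The two inequalities give

$$\bar q=1-\frac T{T_c}(1-q_0)+O(\varepsilon).\tag{14}$$

Every limit point of $P(q)$ has $q_{\min}\le q_0+\varepsilon$ and $q_{\max}\ge1-\varepsilon$. For small $\varepsilon$ this yields (1). ∎

These fluctuations occur within single samples. Take $\mathcal E$ to be all links in (6) and expand to second order in $t$. This gives $\operatorname{Var}Y\le2\,\mathbb E\operatorname{Var}(Y|G)$. We have just seen that $q$ is close in probability to $q_0+(1-q_0)Y/(dN)$. So the mean thermal variance of $q$ is at least half of its total variance, up to an error that vanishes as $M\to\infty$.

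At fixed $M$ and sufficiently high temperature, disagreement percolation [18] gives exponentially decaying correlations and a concentrated overlap. The model therefore has a phase transition in the field.

### 3.6 Dynamical and static response

*Proof of (c).* Fix a cube of side $R<L$ centred at $x$, and freeze the spins outside it at their initial values. The frozen dynamics is reversible for the conditional Gibbs measure in the cube. By the spectral theorem, its autocorrelation at $x$ is at least the correlation between two conditionally independent samples. These samples agree outside the cube, so by (b) their correlation at $x$ is at least $1-2\varepsilon_M$.

Couple the frozen and full dynamics through the same clocks and update variables. They can differ at $x$ at time $t$ only if a chain of successive updates runs from outside the cube to $x$. The probability of such a chain tends to zero as $R\to\infty$, uniformly in $L$ and in the disorder. Let $L\to\infty$ and then $R\to\infty$. ∎

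By the equilibrium fluctuation-dissipation theorem, the response of a spin to a small field that has acted on it for a time $t$ is $\beta(1-C(t))$. In infinite volume this is at most $2\beta\varepsilon_M$ for every $t$. If instead $t\to\infty$ first, (14) shows that the response is

$$\beta(1-\bar q)=\frac{1-q_0}{T_c}+O(\varepsilon).$$

The two limits do not commute. For $h_0>0$ the static response equals $\mathbb E[\sigma_{x,i}h_{x,i}]/h_0^2$, the staggered magnetization measured in [1]. To leading order it does not depend on the temperature in the frozen phase.

## 4 Conclusions

We have proved that $q_{\min}<\bar q<q_{\max}$ in a nearest-neighbour Gaussian spin glass in a magnetic field, in every dimension $d\ge3$. For any field strength, any $T<T_c$ and large fixed $M$, the overlap distribution is close to

$$\frac T{T_c}\,\delta(q-q_0)+\Big(1-\frac T{T_c}\Big)\,\delta(q-1),$$

uniformly in the volume. Thus finite range and finite dimension do not, by themselves, exclude replica symmetry breaking in a field.

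This bears on the preprint [12], which claims that the overlap concentrates in the random-field EA model in every dimension. Its key step identifies the overlap maximized over boundary conditions with $\bar q$. That step chooses a continuity interval at fixed $L$ and then lets $L\to\infty$. The conditional estimate in Section 3.6, together with (14), shows that the corresponding identity is false for the model (2).

The theorem does not decide the EA case studied in [1]. Our walls rely on a gap between agreement and disagreement, which a continuous breaking would not have. We have also not made $M_0$ explicit, determined the transition at finite $M$, or proved the fluctuation-dissipation relation for the aging dynamics after a quench.

## References

[1] G. Parisi, F. Ricci-Tersenghi and J. J. Ruiz-Lorenzo, *On the Dynamics of the 4d Spin Glass in a magnetic field*, arXiv:cond-mat/9711122.

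[2] M. Mézard, G. Parisi and M. A. Virasoro, *Spin Glass Theory and Beyond* (World Scientific, 1987); J. R. L. de Almeida and D. J. Thouless, J. Phys. A **11**, 983 (1978).

[3] D. S. Fisher and D. A. Huse, Phys. Rev. B **38**, 386 (1988).

[4] R. A. Baños et al., Proc. Natl. Acad. Sci. USA **109**, 6452 (2012).

[5] S. Franz, M. Mézard, G. Parisi and L. Peliti, arXiv:cond-mat/9903370.

[6] S. Franz, G. Parisi and F. Ricci-Tersenghi, *Replica symmetry breaking in long-range spin glasses: the Dyson hierarchical model and the one-dimensional ring, with and without a random field*, arXiv:2612.47081.

[7] P. M. Aronow, P. Lopatto, E. Marinari and G. Parisi, *The local overlap law for the Edwards-Anderson model in high dimension*, arXiv:2612.47098.

[8] B. Derrida, Phys. Rev. B **24**, 2613 (1981).

[9] S. Franz, G. Parisi and F. Ricci-Tersenghi, arXiv:0711.4780.

[10] M. C. Angelini and G. Biroli, arXiv:1604.03717.

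[11] J. Yeo and M. A. Moore, arXiv:1208.3044.

[12] C. Itoi and Y. Sakamoto, arXiv:2606.18752.

[13] D. S. Fisher, J. Fröhlich and T. Spencer, J. Stat. Phys. **34**, 863 (1984).

[14] J. Ding and Z. Zhuang, Comm. Pure Appl. Math. **77**, 37 (2024).

[15] M. Ledoux, *The Concentration of Measure Phenomenon* (AMS, 2001), Chapter 5.

[16] M. Madiman and P. Tetali, IEEE Trans. Inform. Theory **56**, 2699 (2010).

[17] Á. Timár, Proc. Amer. Math. Soc. **141**, 475 (2013).

[18] J. van den Berg, Commun. Math. Phys. **152**, 161 (1993); J. van den Berg and C. Maes, Ann. Probab. **22**, 749 (1994).

[19] H. Föllmer, *An entropy approach to the time reversal of diffusion processes*, Lecture Notes in Control and Information Sciences **69** (Springer, 1985).
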